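\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{A finitely presented amenable branch group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a branch group which is both finitely presented and amenable. It is residually finite and just infinite, it is not elementary amenable, and its profinite completion is an iterated wreath product of groups $\SL_N(\F)$. The proof combines short presentations of wreath products, Kleene's recursion theorem and almost invariant product measures.
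\end{abstract}

Branch groups form one of the three classes of just infinite groups. Beginning with the Grigorchuk group $\mathcal G$, they have also been a main source of amenable groups that are not elementary amenable. They have, however, resisted finite presentation. The group $\mathcal G$ is not finitely presented, and Benli \cite{Ben} proved that its profinite completion is not finitely presented either. For $\mathcal G$ and many other amenable groups acting on rooted trees, every finitely presented group mapping onto them contains a non-abelian free subgroup \cite{BGH}.

Whether a finitely presented branch group exists is a long-standing question (see \cite{Gri00,BGS}), and the recent paper \cite{SS} records that no example is known. We show that there is one, and that it can be amenable.

\begin{thm}
There is a finitely presented amenable branch group $G$. It is just infinite and it is not elementary amenable.
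\end{thm}

The proof has three steps.
\begin{enumerate}
\item If a group $H$ is described by a finite complex whose structure is computed by a small circuit, we give a short presentation of a wreath product $H\wr\SL_N(\F)$ (Theorem \ref{t1}).
\item We let the circuit describe the next presentation of the same kind. This yields finitely presented groups $G=G_0,G_1,\dots$ with $G_n\cong G_{n+1}\wr\SL_{N_n}(\F)$, and $G$ acts faithfully on the resulting tree (Theorem \ref{t2}).
\item Two of every three complexes are lines, exponentially longer than their presentations. Along these lines we build almost invariant measures (Theorem \ref{t3}).
\end{enumerate}

Section 1 collects definitions and standard facts. Section 2 states the results and relates them to earlier work. Section 3 contains the proofs.

\medskip
\noindent\textbf{Notation:} Groups act on the right, $h^g=g^{-1}hg$ and $[g,h]=g^{-1}h^{-1}gh$. If $v$ is a homomorphism into a group containing $g$, then $v^g$ is the homomorphism $s\mapsto v(s)^g$. We put $I=\{1,\dots,5\}$.

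\section{Preliminaries}

\subsection*{Wreath products and branch groups}

Let a finite group $A$ act on a finite set $Q$. An element of $H\wr_QA=H^Q\rtimes A$ is written $f\alpha$, and the values $f(q)$ are its \emph{sections}. It acts on $H\times Q$ by $(h,q)\mapsto(hf(q),q\alpha)$. We write $h@q$ for the element of $H^Q$ equal to $h$ at $q$ and to $1$ elsewhere.

A group acting faithfully and level-transitively on a rooted tree is a \emph{branch group} if, for every $n$, the elements supported below a single vertex of level $n$ generate a subgroup $\mathrm{Rist}(n)$ of finite index. Every non-trivial normal subgroup of such a group contains the commutator subgroup of some $\mathrm{Rist}(n)$ \cite[proof of Theorem 4]{Gri00}.

Suppose that $G_n=G_{n+1}\wr_{Q_n}A_n$ for all $n\ge0$, with $A_n$ faithful and transitive on $Q_n$. Then $G_0$ acts on the tree with levels $Q_0\times\dots\times Q_{n-1}$. If this action is faithful, then $G_0$ is a branch group, and $\mathrm{Rist}(n)$ is the whole level stabilizer, a direct power of $G_n$.

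\subsection*{Superperfect groups}

A group is \emph{superperfect} if its first and second integral homology groups vanish. We use the following facts; see \cite[\S\S5, 9]{Mil} for the last two.
\begin{itemize}
\item The class is closed under extensions, hence under finite wreath products.
\item A perfect group is superperfect if and only if all its central extensions split. Homomorphisms from a superperfect group lift uniquely along central extensions. A perfect central extension of a superperfect group has trivial kernel.
\item (Steinberg) For $N\ge5$ the group $\SL_N(\F)$ is superperfect. It is presented by the elementary matrices and the Steinberg relations, each of which involves at most four indices.
\end{itemize}

Fix the superperfect group $S=\SL_2(\mathbb F_5)\times\SL_2(\mathbb F_7)$, with surjections onto $\Alt(I)$ and onto $\SL_3(\F)$. All our presentations are presentations \emph{over $S$}. This means that $\langle V\mid\mathcal R\rangle$ is the free product of copies of $S$ indexed by a finite set $V$, modulo a finite set $\mathcal R$ of words in the \emph{letters} $v(s)$, $v\in V$, $s\in S$. Thus a generator is a homomorphism from $S$, and an equation between such homomorphisms stands for $|S|$ relators. Such a group is perfect, and is finitely presented in the ordinary sense.

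\subsection*{Schemes}

\begin{defn}
A \emph{scheme} consists of
\begin{itemize}
\item a set $P\subseteq\{0,1\}^m$, $m\ge3$, containing the zero string $0$ and at least one other point;
\item a finite set $E$ and a transitive action on $P$ of the free product $U=\langle E\mid\ \rangle$;
\item an integer $c$ and, for each word $\rho$ of length at most $c$, a possibly empty set $D_\rho\subseteq P$ of fixed points of $\rho$.
\end{itemize}
We say that $\rho$ is \emph{imposed} at the points of $D_\rho$. Let $\cN$ be generated by the elements $g\rho g^{-1}$ with $0g\in D_\rho$. The \emph{group of the scheme} is $H=\mathrm{Stab}_U(0)/\cN$.
\end{defn}

Equivalently, $H$ is the fundamental group of the following complex. It has vertex set $P$ and an edge from $p$ to $pg$ for each letter $g$. It has $2$-cells for the multiplication table of each generator at each point, and for each $\rho$ at each point of $D_\rho$.

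Put $\tilde P=\cN\backslash U$. A \emph{transversal} is a choice of $r_p\in U$ with $0r_p=p$ and $r_0=1$. It identifies $\tilde P$ with $H\times P$, on which $g\in U$ acts by
\[(h,p)\mapsto(h\cdot r_p\,g\,r_{pg}^{-1},\,pg).\]

\subsection*{Almost invariant measures}

A finitely supported probability measure $\nu$ on a group is \emph{$(\Sigma,\varepsilon)$-invariant} if $\|\nu g-\nu\|_1\le\varepsilon$ for all $g\in\Sigma$. By Reiter's criterion, a group generated by a finite set $\Sigma$ is amenable if such measures exist for every $\varepsilon>0$.

Given measures $\mu_q$, $q\in Q$, on $H$, let $\mu$ be the law of $\alpha f\in H\wr_QA$, where $\alpha$ is uniform in $A$ and $f$ is independent of $\alpha$ with law $\bigotimes_q\mu_q$. For $f\in H^Q$ and $\alpha\in A$ we then have
\begin{equation}\label{prod}
\|\mu f-\mu\|_1\le\sum_q\|\mu_qf(q)-\mu_q\|_1,\qquad
\|\mu\alpha-\mu\|_1=\Big\|\bigotimes_q\mu_q-\bigotimes_q\mu_{q\alpha}\Big\|_1 .
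\end{equation}

\section{Main Theorems}

\subsection*{Short presentations of wreath products}

Presentations much smaller than the group they define are known for finite simple groups \cite{GKKL} and for direct powers of superperfect groups \cite{Bri}. The usual presentation of a permutational wreath product \cite{Cor} contains a full presentation of $H$. In ours, the relations of $H$ are stored in a circuit.

Fix a scheme $\cS$ with group $H$, and a transversal. Put $\Omega=P\times I$; we call $P\times\{a\}$ the \emph{sheet} $a$. Let $A$ be the special linear group of the $\F$-space with basis $\Omega\sqcup\{*,*'\}$, and let $Q$ be the set of non-zero vectors. Then $\Omega\subset Q$ and $H\wr_\Omega\mathrm{Sym}(\Omega)\le H\wr_QA$. For $u\in\Omega$ we define two objects that fix all basis vectors other than $*,*',u$:
\begin{itemize}
\item $b_u:S\to A$ acts through $\SL_3(\F)$ on the span of $*,*',u$;
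\item $y_u\in b_u(S)$ is the transvection $*\mapsto*+u$.
\end{itemize}
For non-empty $J\subseteq\Omega$, the $b_u$ with $u\in J$ generate the special linear group on $J\cup\{*,*'\}$.

A \emph{circuit} is a sequence of \emph{wires}, each computing a subset of $\{0,1\}^m$. It starts with the wire $\mathbf1$, computing the whole cube, and the inputs $X_l=\{p:p_l=1\}$, $l\le m$. Every later wire is the intersection of two earlier wires or the complement of one. Choose a circuit with a designated wire for each of the \emph{test sets}
\[\{0,1\}^m\setminus P,\qquad\{0\},\qquad (X_l\cap P)g\ \ (g\text{ a letter of }U),\qquad D_\rho .\]

The group $\Gamma(\cS)$ has the following generators, listed with their intended images under a homomorphism $\phi:\Gamma(\cS)\to H\wr_QA$.
\begin{itemize}
\item $e_a$, for $e\in E$ and $a\in I$. It acts on $H\times\Omega=\tilde P\times I$ as $e$ on $\tilde P\times\{a\}$, and trivially elsewhere.
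\item $\kappa_w$, for each wire $w$. It permutes $\{p\}\times I$ through $\Alt(I)$ for every $p\in w\cap P$.
\item $\kappa'_w$, for each wire $w$. Its image is $\phi(\kappa_w)^{\bar y}$, where $\bar y=\prod_{p\in P}y_{(p,1)}$.
\item $\beta_a$, for $a\in I$. Its image is $b_{(0,a)}$.
\end{itemize}
For a word $g$ in the letters of $U$, let $g_a$ be the corresponding word in the $e_a$, and put $\Delta(g)=g_1g_2\cdots g_5$. Write each $s\in S$, once and for all, as a product of commutators $\prod_k[s_k,s_k']$. The relations are as follows.
\begin{itemize}
\item[(R1)] For any three inputs, $\kappa_{\mathbf1}$ and the three $\kappa_{X_l}$ satisfy a fixed presentation of $S^{\{0,1\}^3}$ on its constant and coordinate copies of $S$. For the later wires,
\[\kappa_{w\cap w'}(s)=\prod_k[\kappa_w(s_k),\kappa_{w'}(s_k')],\qquad\kappa_{\neg w}(s)=\kappa_{\mathbf1}(s)\kappa_w(s)^{-1}.\]
The generator $\kappa_{\{0,1\}^m\setminus P}$ is trivial. The same holds for $\kappa'$.
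\item[(R2)] $e_a$ commutes with $e'_b$ for $a\ne b$, and $e_a^{\kappa_{\mathbf1}(s)}=e_{as}$.
\item[(R3)] $\kappa_{\mathbf1}^{\Delta(g)}=\kappa_{\mathbf1}$ and $\kappa_{X_l}^{\Delta(g)}=\kappa_{(X_l\cap P)g}$ for each letter $g$. The same holds for $\kappa'$.
\item[(R4)] $\rho_1$ commutes with $\kappa_{D_\rho}$.
\item[(R5)] The $\beta_a$ satisfy a fixed presentation of $\SL_7(\F)$ on the $b_{(0,a)}$. The letters of $\kappa_{\{0\}}$ and $\kappa'_{\{0\}}$ equal fixed words in the $\beta_a$ that express their images in this $\SL_7(\F)$.
\item[(R6)] $\beta_a$ commutes with $e_b$ for $b\ne a$, and with every $\kappa_{X_l}$.
\end{itemize}
All relators have length at most $2c+c_*$ for an absolute constant $c_*\ge4$. For fixed $c$, their number is polynomial in $|E|$ and the number of wires, however large $P$ is.

\begin{theorem}\label{t1}
Suppose $H$ is perfect. Then $\Gamma(\cS)$ is superperfect, and $\phi$ is a surjective homomorphism with central kernel. In particular $\phi$ is an isomorphism if $H$ is superperfect. If $E'\subseteq E$ generates a subgroup transitive on $\tilde P$, then $\Gamma(\cS)$ is generated by the $\beta_a$ and the $e_a$ with $e\in E'$.
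\end{theorem}

\subsection*{A finitely presented branch group}

Finitely generated groups that decompose repeatedly as wreath products were constructed by P.~Neumann \cite{Neu} and Segal \cite{Seg}. Bartholdi \cite{Bar} gave recursive presentations and a theorem on non-finite presentability for contracting regular branch groups. That theorem does not concern our group, whose tree has unbounded valency.

We use linear groups rather than alternating ones because the Schur multipliers of the levels must not accumulate. This is the kind of homological obstruction found in \cite{Ben}, and by Vannacci \cite{Van} for iterated wreath products. Our use of the recursion theorem is borrowed from the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}.

\begin{theorem}\label{t2}
There are finitely presented perfect groups $G=G_0,G_1,\dots$ and integers $N_n\to\infty$ such that
\[G_n\cong G_{n+1}\wr_{\F^{N_n}\setminus\{0\}}\SL_{N_n}(\F)\qquad(n\ge0)\]
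and the resulting action of $G$ on a rooted tree is faithful.
\end{theorem}

\subsection*{Amenability and the profinite completion}

The first finitely presented amenable group that is not elementary amenable was an HNN-extension of $\mathcal G$ \cite{Gri98}. The other examples listed in \cite{BGH} are HNN-extensions too, and so map onto $\mathbb Z$. An infinite finitely presented simple amenable group was constructed recently in \cite{OAI}. The group $G$ is of a different kind, being residually finite and just infinite.

We prove amenability by looking at a sparse sequence of levels, in the spirit of Erschler \cite{Ers}. The product measures in Lemma \ref{measure} adapt an idea of Juschenko and Monod \cite{JM} and of Juschenko, Nekrashevych and de la Salle \cite{JNS}.

\begin{theorem}\label{t3}
The group $G$ constructed for Theorem \ref{t2} is amenable.
\end{theorem}

\begin{theorem}\label{t4}
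The group $G$ is a just infinite branch group and is not elementary amenable. Its profinite completion is the infinitely iterated wreath product of the groups $\SL_{N_n}(\F)$. This completion is finitely presented and contains every countably based profinite group, in particular $\hat{\mathcal G}$.
\end{theorem}

We make no claim about the growth of $G$. The existence of a finitely presented group of intermediate growth is not settled here.

\section{Proofs of Theorems}

\subsection{Presentations of wreath products}

In this subsection $\Gamma=\Gamma(\cS)$ and $H$ is perfect.

\begin{lem}\label{boole}
The generators $\kappa_w$ and the relations (R1) present $S^P$, with $\kappa_w(s)$ equal to $s$ on $w\cap P$ and to $1$ elsewhere.
\end{lem}

\begin{proof}
The later wires can be eliminated by Tietze transformations. The last relation kills exactly the coordinates outside $P$, since $S$ is perfect. So it suffices to show that the group $B$ defined by $\kappa_{\mathbf1}$, the $\kappa_{X_l}$ and the relations on triples is $S^{\{0,1\}^m}$. It maps onto that group because $S$ is perfect.

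Fix $l$. Let $B_l^1$ be generated by the words for $\kappa_{X_l\cap X_j}$, $j\le m$. Let $B_l^0$ be generated by the words for $\kappa_{\neg X_l}$ and $\kappa_{X_j\setminus X_l}$, $j\le m$. By the relations on triples, these two subgroups commute and generate $B$. Hence both are normal.

Since $B$ is perfect, it equals the $m$-fold commutator $[B_1^0B_1^1,\dots,B_m^0B_m^1]$. It is therefore generated by the subgroups $B_p=\bigcap_lB_l^{p_l}$, $p\in\{0,1\}^m$. The subgroup $M_p=\prod_lB_l^{1-p_l}$ centralizes $B_p$. Modulo $M_p$, each $\kappa_{X_l}$ is trivial or equal to $\kappa_{\mathbf1}$, according to $p_l$. So $M_p$ is the kernel of evaluation at $p$. The kernel of $B\to S^{\{0,1\}^m}$ is thus $\bigcap_pM_p$, which is central. It is trivial because $B$ is perfect and the target is superperfect.
\end{proof}

\begin{lem}
The map $\phi$ respects (R1)--(R6).
\end{lem}

\begin{proof}
The element $\bar y$ fixes every vector in $\Omega$ and commutes with the permutation matrices that preserve sheet $1$. So it commutes with every $\phi(e_a)$, and the relations (R1) and (R3) for $\kappa'$ follow from those for $\kappa$. Also $\phi(\kappa'_{\{0\}})$ is the conjugate of $\phi(\kappa_{\{0\}})$ by $y_{(0,1)}$, so it lies in the group $\SL_7(\F)$ of (R5). In (R4), the two sides have disjoint supports in $\tilde P\times I$. For (R6), note that $b_{(0,a)}$ fixes every vector in $\Omega$ except $(0,a)$, and that $0\notin X_l$. The other relations are immediate.
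\end{proof}

Let $K$ and $K'$ be the images of $S^P$ in $\Gamma$ given by $\kappa$ and $\kappa'$. By (R3), $\Delta(U)$ acts on each of them by permuting coordinates. Let $\Pi$ be generated by $K$ and the $e_a$. It acts on $\tilde P\times I=H\times\Omega$ through $\phi$.

\begin{lem}\label{family}
There are homomorphisms $\beta_\omega:S\to\Gamma$, $\omega\in\tilde P\times I$, with $\beta_{(\cN,a)}=\beta_a$ and $\beta_\omega^\pi=\beta_{\omega\pi}$ for all $\pi\in\Pi$. Their images generate $\Gamma$.
\end{lem}

\begin{proof}
For $g\in U$ put $\beta_{g,a}=\beta_a^{g_a}=\beta_a^{\Delta(g)}$. By (R2) and (R6), conjugation by $g'_b$ sends $\beta_{g,a}$ to $\beta_{gg',a}$ if $b=a$, and fixes it otherwise.

The $\kappa_{X_l}$ generate $S^{P\setminus\{0\}}$. So (R5) and (R6) give $\beta_a^k=\beta_{a\,k(0)}$ for $k\in S^P$. Conjugating by $\Delta(g)$, we get
\begin{equation}\label{lamp}
\beta_{g,a}^k=\beta_{g,\,a\,k(0g)} .
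\end{equation}

Suppose that $0g\in D_\rho$. By \eqref{lamp}, $\beta_{g,1}$ is the conjugate of $\beta_{g,2}$ by a letter of $\kappa_{D_\rho}$. The element $\rho_1$ commutes with $\beta_{g,2}$, and with that letter by (R4). Hence $\beta_{g\rho,1}=\beta_{g,1}$. Conjugation by $\kappa_{\mathbf1}$ gives the same on every sheet. It follows that $\beta_{g,a}$ depends only on $(\cN g,a)$, which proves the first assertion.

Let $\Gamma_*$ be generated by the $\beta_\omega$. It is normalized by $\Pi$. By (R5) it contains the $0$-th coordinates of $K$ and $K'$, hence all of $K$ and $K'$. So $\Gamma_*$ is normal. In $\Gamma/\Gamma_*$, (R2) shows that the five copies of $U$ coincide and commute. This quotient is therefore abelian and perfect, hence trivial.
\end{proof}

\begin{lem}\label{central}
The map $\phi$ is surjective and its kernel is central.
\end{lem}

\begin{proof}
Put $\bar\Gamma=\Gamma/Z(\Gamma)$. We construct $\psi:H\wr_QA\to\bar\Gamma$ such that $\psi\phi$ is the projection. Put $u=(0,1)$ and $u'=(0,2)$.

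\emph{The permutational part.} By Lemma \ref{family}, $\Pi\cap\ker\phi$ is central. So the projection induces a homomorphism $\psi_1:\phi(\Pi)\to\bar\Gamma$.

We claim that $\phi(\Pi)$ contains $H\wr_\Omega\Alt(\Omega)$. Conjugating $\phi\kappa_{\{0\}}(S)$ by the image of $(r_{p_1})_1\cdots(r_{p_5})_5$ gives the alternating group of $\{(p_1,1),\dots,(p_5,5)\}$. These groups generate $\Alt(\Omega)$. If $g\in\mathrm{Stab}_U(0)$ represents $h\in H$, then $\phi(g_1)$ conjugates $\phi\kappa_{\{0\}}$ in the same way as $h@u$ does. So $\phi(\Pi)$ contains $h^{-1}@u\cdot h@(0,a)$ for each $a\ne1$. Commutators of such elements with $a=2$ and $a=3$ generate $H@u$, since $H$ is perfect. This proves the claim.

We have $\phi(\beta_{(1,v)})=b_v$ for $v\in\Omega$, where $(1,v)\in H\times\Omega$. Hence $\phi(\Gamma)$ also contains $A$, and $\phi$ is onto.

\emph{The linear part.} The group $\Alt(\Omega)$ is $4$-transitive. So any four of the $\beta_{(1,v)}$ are simultaneously conjugate to $\beta_1,\dots,\beta_4$. By (R5), for each four-element set $J\subset\Omega$, the assignment $b_v\mapsto\beta_{(1,v)}$, $v\in J$, extends to the special linear group on $J\cup\{*,*'\}$. These homomorphisms agree on the elementary matrices they share. By Steinberg's presentation they define a homomorphism $\psi_2:A\to\bar\Gamma$.

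For $x\in A$ and $\alpha\in\Alt(\Omega)$ we have $\psi_2(x^\alpha)=\psi_2(x)^{\psi_1(\alpha)}$, since this holds for $x\in b_v(S)$. The maps $\psi_1$ and $\psi_2$ agree on $\phi\kappa_{\{0\}}(S)$ by (R5). They therefore agree on its normal closure $\Alt(\Omega)$.

\emph{Joining the parts.} We omit $\psi_1$ and $\psi_2$ from the notation and compute in $\bar\Gamma$. By Lemma \ref{family}, $H@v$ commutes with $b_{v'}$ whenever $v\ne v'$. We show that $H@u$ also commutes with $y_u$.

If $1s=2$, then $\kappa_{\{0\}}(s)^{-1}\kappa'_{\{0\}}(s)=y_uy_{u'}$ by (R5). Let $g\in\mathrm{Stab}_U(0)$ represent $h$. Then $\Delta(g)$ centralizes $\kappa_{\{0\}}$ and $\kappa'_{\{0\}}$, hence $y_uy_{u'}$. It conjugates $b_u$ as $h@u$ does, and $b_{u'}$ as $h@u'$ does. Therefore
\[\delta(h):=y_u^{-1}\,y_u^{h@u}=y_{u'}\,\big(y_{u'}^{h@u'}\big)^{-1}.\]
The first expression lies in $\langle y_u,H@u\rangle$, and the second commutes with this subgroup. So $\delta$ is a homomorphism from $H$ to the centre of this subgroup. It is trivial because $H$ is perfect.

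The stabilizer of the vector $u$ in $A$ is generated by $y_u$ and the $b_v$ with $v\ne u$. We have shown that it commutes with $H@u$. Moreover $H@u$ commutes with its conjugate $H@u'$, and $A$ is $2$-transitive on $Q$. Hence $\psi_2$ and the restriction of $\psi_1$ to $H\wr_\Omega\Alt(\Omega)$ extend to a homomorphism $\psi$ on $H\wr_QA$.

Finally, $\psi\phi$ agrees with the projection on each $\beta_{(h,v)}$, whose image under $\phi$ is $b_v^{h@v}$. By Lemma \ref{family} it is the projection.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t1}.} The statement on generators follows from Lemma \ref{family}. In view of Lemma \ref{central}, it remains to split an arbitrary central extension of $\Gamma$.

Lift each generator, in the unique way. The relations (R1) and the first part of (R5) hold in the superperfect groups $S^P$ and $\SL_7(\F)$. The maps of these groups to $\Gamma$ lift, so by uniqueness the lifted generators satisfy these relations. Every other relation says that a conjugate of one homomorphism $S\to\Gamma$ equals another. By uniqueness again, it also holds for the lifts. \qed

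\subsection{Construction of the group}

We need two kinds of schemes.

\medskip
\noindent\emph{Subdivision schemes.} Let $H$ have a presentation over $S$ with relators of length at most $C$, where $C\ge3$. Let $\cX$ be its presentation complex. It has one vertex, one loop for each letter, and polygons for the relators and the multiplication tables. The second barycentric subdivision $\cX'$ is simplicial. Form $\cX_L$ by cutting each edge of $\cX'$ into $L$ edges and each triangle into $L^2$ triangles, by lines parallel to the sides.

Let $E$ be the set of edges of $\cX_L$. Let $P$ consist of the vertices of $\cX_L$ and three extra points for each edge, with $0$ the vertex of $\cX$. The generator $e$ acts through $\Alt(5)$ on the two endpoints and three extra points of $e$, and fixes all other points. Impose every letter at every point that it fixes. At each vertex $p$, impose the three-letter words that carry $p$ around the three sides of a triangle.

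In the complex of this scheme, the letters of one generator span a disjoint union of simply connected pieces. So the group of the scheme is $\pi_1(\cX_L)=H$, and we can take $c=3$.

\begin{lem}\label{subdiv}
For a suitable transversal the following hold.
\begin{enumerate}
\item[(a)] Under $\phi$, all sections of letters are words of length at most $C$.
\item[(b)] Any set of fewer than $L/3$ generators of $\Gamma(\cS)$ is mapped by $\phi$ into a conjugate of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Join each vertex of $\cX_L$ to $0$ within the cell of $\cX$ that carries it. Treat the extra points of an edge like its first endpoint. Each edge, together with the paths chosen at its ends, is then homotopic to a subword of the boundary of a polygon, or to the inverse of one.

(b) Consider a connected subgraph of $\cX_L$ with fewer than $L/3$ edges. At any one of its vertices, some barycentric coordinate of $\cX'$ is at least $1/3$. This coordinate changes by at most $1/L$ along an edge. So the subgraph lies in an open star of $\cX'$, and its loops are null-homotopic.

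Hence there is another transversal for which all the given generators have trivial sections. Changing the transversal conjugates the $\phi(e_a)$ by some $f\in H^\Omega$, where $f(p,a)$ is independent of $a$ and trivial for $p=0$. Such an $f$ commutes with the images of all the $\kappa_w$, $\kappa'_w$ and $\beta_a$. This proves (b).
\end{proof}

\medskip
\noindent\emph{Line schemes.} Let $m$ be even and large, and let $P=\{0,1,\dots,2^{m-1}\}$, written in binary. Two generators $\ell_0$ and $\ell_1$ act through $\Alt(5)$ on the blocks $\{4k,\dots,4k+4\}$, with $k$ even and $k$ odd respectively. Their letters are imposed at every point they fix. All other generators act trivially on $P$ and are called \emph{loops}. Some loops are declared \emph{constant}.

We choose a non-empty set of at most $2^{m/10}$ positive multiples of $2^{m/2}$, called \emph{slots}. We impose
\begin{itemize}
\item the commutators of letters of constant loops with letters of $\ell_0,\ell_1$, at every point;
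\item the letters of the non-constant loops, at every point that is not a slot;
\item at each slot, some prescribed words in the loops.
\end{itemize}

The letters of $\ell_0$ and $\ell_1$ span a simply connected complex, and we take the transversal in $\langle\ell_0,\ell_1\rangle$. The group of the scheme then has one generator for each constant loop, and one for each pair of a non-constant loop and a slot. Its relators are the prescribed words. Under $\phi$, every section of a letter is a letter or is trivial.

Now let $H=\langle V\mid\mathcal R\rangle$, with $\mathcal R\neq\emptyset$ and all relators padded by trivial letters to a common length $c\ge4$. For a relator $j=v_1(s_1)\cdots v_c(s_c)$, define a line scheme $\cL_j$ as follows.
\begin{itemize}
\item It has one slot for each $v\in V$, at a position independent of $j$.
\item It has one non-constant loop $\lambda$, and constant loops $d_1,\dots,d_c$.
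\item At the slot $v_k$ we impose $d_k=\lambda$. At the slot $v_1$ we also impose $d_1(s_1)\cdots d_c(s_c)$.
\end{itemize}
The group of $\cL_j$ is $H_j=\langle V\mid j\rangle$. By Theorem \ref{t1}, $\Gamma(\cL_j)$ is generated by the twenty generators
\[T=\{\beta_a,\ (\ell_0)_a,\ (\ell_1)_a,\ \lambda_a: a\in I\}.\]

\begin{lem}\label{star}
Let $\Gamma$ be the free product of the groups $\Gamma(\cL_j)$, $j\in\mathcal R$, with their copies of $T$ identified. If $H$ is superperfect, the maps $\phi$ induce an isomorphism $\Gamma\to H\wr_QA$.
\end{lem}

\begin{proof}
Apply Theorem \ref{t1} to the line scheme with the same slots, the single loop $\lambda$ and no prescribed words. This gives a surjection from $F=\langle T\mid\ \rangle$ onto $\langle V\mid\ \rangle\wr_QA$. Hence the kernel of $F\to H\wr_QA$ is the product of the kernels $F_j$ of the maps $F\to H_j\wr_QA$.

The image of $F_j$ is central in $\Gamma(\cL_j)$, and $\Gamma(\cL_j)$ maps onto $\Gamma$. So $\Gamma$ is a perfect central extension of the superperfect group $H\wr_QA$.
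\end{proof}

\medskip
\noindent\emph{The presentations.} The relations (R1)--(R6) refer to a scheme only through $m$, $E$, $c$ and the circuit. Each test set is specified by a \emph{label}, which records its kind and, where relevant, the pair $(l,g)$ or the word $\rho$. Put
\[m_i=8^i,\quad t_i=2^{i^2},\quad c_2=3,\quad c_1=2c_2+c_*,\quad c_0=2c_1+c_*,\quad C=2c_0+c_* .\]

Let $M$ be a one-tape Turing machine and $\sigma$ a string. Consider the circuit on $m_i$ inputs that contains one Cook--Levin tableau for each label \cite[\S9.3]{Sip}. This tableau computes the set of $p$ such that $M$ accepts $(i,\sigma,\text{label},p)$ within $t_i$ steps. A wire is named by its label, its row and column, and an index bounded in terms of $M$. These names do not depend on $\sigma$. The gate defining a wire can be read off from its name, $i$, $\sigma$ and the description of $M$, \emph{without running $M$}.

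Let $\cP(i,\sigma,E,c)$ be the presentation (R1)--(R6) written with this circuit. It makes sense for every $M$, whether or not the sets computed come from a scheme. For large $i$ we define the following presentations, in this order. Congruences are modulo $3$.
\begin{itemize}
\item For $i\equiv1$ and a string $j$, let $\cP_{i,j}=\cP(i,j,\{\ell_0,\ell_1,\lambda,d_1,\dots,d_{c_1}\},c_1)$. Its set of generators $V_i$ is independent of $j$.
\item For $i\equiv0$, let $\cP_i=\cP(i,\emptyset,\{\ell_0,\ell_1\}\sqcup V_{i+1},c_0)$.
\item For $i\equiv2$, let $\cP_i=\cP(i,\emptyset,E,c_2)$, where $E$ is the edge set of the complex $\cX_L$ built from $\cP_{i+1}$ with $L=t_i$.
\end{itemize}
Their relators have length at most $c_0$, $C$ and $c_1$ respectively. We want them to be the presentations of the following \emph{intended schemes}, all with $m=m_i$.
\begin{itemize}
\item For $i\equiv2$: the subdivision scheme of $\cP_{i+1}$ with $L=t_i$.
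\item For $i\equiv1$ and a relator $j$ of $\cP_{i+1}$: the scheme $\cL_j$ built from $\cP_{i+1}$.
\item For $i\equiv0$: the line scheme with set of loops $V_{i+1}$, in which the loops in $T$ are constant. It has one slot for each relator $j$ of $\cP_{i+2}$, and at this slot we impose the relators of $\cP_{i+1,j}$.
\end{itemize}
A slot whose name has binary code $k$ is placed at $(k+1)2^{m_i/2}$. The points of a subdivision scheme are encoded by their names, padded with zeros, with the base vertex encoded by $0$.

\begin{lem}\label{kleene}
There are a machine $M$ and an integer $i_0\equiv0$ such that, for all $i\ge i_0$, the intended schemes are defined and the circuits compute their test sets.
\end{lem}

\begin{proof}
For fixed $M$, all generators of the presentations with index $i$ have names of length $O(i^2)$. For $i\equiv1$ this holds because $E$ is fixed and $\log t_i=i^2$. For $i\equiv0$, a name involves boundedly many names from $V_{i+1}$. For $i\equiv2$, a simplex of $\cX_L$ is named by a cell of $\cX$, a bounded amount of further data, and integers at most $t_i$. A cell of $\cX$ is in turn a word of bounded length in the letters of $\cP_{i+1}$.

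Since $m_i=8^i$, the points and slots fit as required once $i$ is large. Moreover, one can test whether a string is a generator or a relator of one of these presentations in time polynomial in $i$ and the length of the description of $M$. The same holds for incidence in $\cX_L$. These tests inspect names and gates only.

Membership of $p$ in a test set of an intended scheme is decided by boundedly many such tests, together with arithmetic on $m_i$-bit numbers. So there is a single algorithm which, given the description of $M$ and a query $(i,\sigma,\text{label},p)$, decides this membership. It never runs $M$, and for fixed $M$ it takes time polynomial in $m_i$. On malformed queries, or when $i$ is too small for the intended scheme to be defined, it may answer arbitrarily.

By Kleene's recursion theorem \cite[\S6.1]{Sip}, there is a machine $M$ that first writes down its own description and then runs this algorithm on it. This costs only a polynomial overhead. Since $t_i$ eventually exceeds every polynomial in $m_i$, the tableaux give the correct answers for all large $i$.
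\end{proof}

Fix such $M$ and $i_0$, with $i_0$ so large that $t_{i_0}>3(c_1+1)$. For $i\ge i_0$, let $A_i$ and $Q_i$ be the group $A$ and the set $Q$ of the schemes with index $i$. For $i\equiv0,2$, let $\Gamma_i$ be the group presented by $\cP_i$. For $i\equiv1$, let $\Gamma_i$ be the group of Lemma \ref{star} formed from the $\cP_{i,j}$. Its letters are the letters of all these presentations.

\medskip
\noindent\textbf{Proof of Theorem \ref{t2}.} We claim that
\begin{equation}\label{tower}
\Gamma_i\cong\Gamma_{i+1}\wr_{Q_i}A_i\qquad(i\ge i_0).
\end{equation}
For $i\equiv0$ and $i\equiv2$, the group of the intended scheme is $\Gamma_{i+1}$, which is perfect. So these $\Gamma_i$ are superperfect by Theorem \ref{t1}. That theorem now gives \eqref{tower} for $i\equiv2$, and Lemma \ref{star} gives it for $i\equiv1$. In particular $\Gamma_i$ is superperfect for $i\equiv1$ too. Theorem \ref{t1} then gives \eqref{tower} for $i\equiv0$.

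Put $G_n=\Gamma_{i_0+n}$. These groups are perfect and finitely presented, and the dimensions of the $A_i$ tend to infinity.

Let $g\in G$ be a word of length $k$ acting trivially on the tree. At each step of \eqref{tower}, the sections of a letter have length at most $C$. So the sections of $g$ in $\Gamma_i$ have length at most $C^ik$. Choose $i\equiv2$ with $C^ik<t_i/3$. By Lemma \ref{subdiv}(b), each of these sections lies in a conjugate of $A_i$. It also acts trivially on $Q_i$, so it is trivial. Hence $g=1$. \qed

\subsection{Amenability}

Consider a line scheme and a homomorphism from its group to a group $H$, so that the letters of $\Gamma(\cS)$ map into $H\wr_QA$. Let $\Sigma_0\subset H$ be the image of the letters of the constant loops. For a slot $j$, let $\Sigma_j\supseteq\Sigma_0$ be the image of the letters of all loops at $j$.

\begin{lem}\label{measure}
Suppose that for every slot $j$ there is a $(\Sigma_j,\varepsilon)$-invariant measure $\nu_j$ on $H$. Then there is a measure on $H\wr_QA$ which is invariant under all letters of $\Gamma(\cS)$ up to an error of
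\[\max\big(2^m\varepsilon,\ 51\cdot2^{-m/5}\big).\]
\end{lem}

\begin{proof}
Let $\nu_0$ be any one of the $\nu_j$. Put $R=2^{m/2}$, and let $n\le2^{m/10}$ be the number of slots. For $p\in P$, let $j(p)$ be a nearest slot and put
\[\theta(p)=\min\Big(\frac\pi2,\ \frac{2\pi\,|p-j(p)|}{R}\Big),\qquad
\mu_{(p,a)}=\cos^2\theta(p)\,\nu_{j(p)}+\sin^2\theta(p)\,\nu_0 .\]
Put $\mu_q=\nu_0$ for $q\in Q\setminus\Omega$. Note that also $\mu_{(0,a)}=\nu_0$. We apply \eqref{prod} to the resulting measure $\mu$.

The letters of $\kappa_w$, $\kappa'_w$ and $\beta_a$ map into $A$. They preserve each set $\{p\}\times I$ with $p\ne0$. So they preserve the function $q\mapsto\mu_q$, and hence $\mu$.

A letter of a loop maps into $H^\Omega$ and has at most $2^m$ non-trivial sections. At a slot $j$ the section lies in $\Sigma_j$, and $\mu_q=\nu_j$. Elsewhere the section is trivial or lies in $\Sigma_0$, and $\mu_q$ is $(\Sigma_0,\varepsilon)$-invariant. The error is therefore at most $2^m\varepsilon$.

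A letter of $\ell_0$ or $\ell_1$ maps to a permutation matrix $\alpha$. It moves the points of one sheet by at most $4$ and preserves $Q\setminus\Omega$. There are at most $nR$ vectors $q$ with $\mu_q\ne\mu_{q\alpha}$. For each of them, the two measures are mixtures of the same $\nu_j$ and $\nu_0$, with angles $\theta,\theta'$ differing by at most $8\pi/R$. By the Cauchy--Schwarz inequality,
\[\big\langle\sqrt{\mu_q},\sqrt{\mu_{q\alpha}}\big\rangle\ge\cos(\theta-\theta')\ge1-32\pi^2/R^2 .\]
This inner product is multiplicative in tensor products. For the two product measures in \eqref{prod} it therefore has a value $x\ge1-32\pi^2n/R$. Their $\ell^1$-distance is at most
\[2\sqrt{1-x^2}\le16\pi\sqrt{n/R}\le51\cdot2^{-m/5}.\qedhere\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t3}.} Let $i\equiv0$ and $i\ge i_0$. We use Lemma \ref{measure} twice.

First fix a relator $j$ of $\cP_{i+2}$. Consider the scheme $\cL_j$ with index $i+1$, and the map $H_j\to\Gamma_{i+2}$. At each slot, the letters of the loops involve at most $c_1+1$ generators of $\Gamma_{i+2}$. By Lemma \ref{subdiv}(b) these generate a finite group, whose uniform measure is exactly invariant. So Lemma \ref{measure} applies with $\varepsilon=0$. Since $m_{i+1}=8m_i$, it gives a measure on $\Gamma_{i+1}$ which is invariant under the letters of $\cP_{i+1,j}$ up to $51\cdot2^{-8m_i/5}$.

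These letters form the set $\Sigma_j$ for the line scheme with index $i$. A second application of Lemma \ref{measure} gives a measure $\nu$ on $\Gamma_i$ which is invariant under all letters of $\Gamma_i$ up to
\[\max\big(51\cdot2^{m_i-8m_i/5},\ 51\cdot2^{-m_i/5}\big)=51\cdot2^{-m_i/5}.\]

Now write $G=\Gamma_i\wr W$, where $W$ is the finite iterated wreath product of $A_{i_0},\dots,A_{i-1}$. A letter of $\Gamma_k$ has at most $2^{m_k}$ non-trivial sections in $\Gamma_{k+1}$, each of length at most $C$. So the sections in $\Gamma_i$ of a letter of $G$ have total length at most
\[\prod_{k=i_0}^{i-1}C\,2^{m_k}\le C^i\,2^{m_i/7}.\]
Apply \eqref{prod} with every $\mu_q$ equal to $\nu$. The resulting measure on $G$ is invariant under the letters of $G$ up to
\[51\,C^i\,2^{m_i/7-m_i/5},\]
which tends to $0$ as $i\to\infty$. Hence $G$ is amenable. \qed

\subsection{Normal subgroups and the profinite completion}

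\noindent\textbf{Proof of Theorem \ref{t4}.} By Theorem \ref{t2}, $G$ is a branch group in which $\mathrm{Rist}(n)$ is the stabilizer of level $n$ and is perfect. So every non-trivial normal subgroup contains a level stabilizer. Thus $G$ is just infinite, and $\hat G$ is the inverse limit of the finite iterated wreath products.

The completion of a finitely presented group is a finitely presented profinite group. Letting the groups $\SL_{N_n}(\F)$ act on separate coordinates embeds $\prod_n\SL_{N_n}(\F)$ in $\hat G$. Since $N_n\to\infty$, this product contains every countable product of finite groups, and hence every countably based profinite group.

Elementary amenable groups are obtained from finite and abelian groups by extensions and directed unions \cite{Chou}. By transfinite induction on this construction, every infinite finitely generated one has a finite index subgroup mapping onto $\mathbb Z$. On the other hand, every finite index subgroup of $G$ contains a perfect subgroup of finite index, and so has finite abelianization. Hence $G$ is not elementary amenable. \qed

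\medskip
Theorems \ref{t2}, \ref{t3} and \ref{t4} together prove the theorem stated at the beginning.

\end{document}
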